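\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\baselineskip=17pt

\title[Omega results of both signs]{Omega results of both signs for sifted divisor and circle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
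We prove that the lattice point remainder for the disc of radius $\sqrt x$ centred at $(\frac12,\frac12)$ is $\Omega_\pm\big(x^{1/4}(\log x)^{\kappa}\big)$ for every $\kappa<1/4$. The same holds for the remainders in the sums of $d(n)$ and $r(n)$ over the integers coprime to any fixed $q\geq 2$. The exponent $1/4$ is conjecturally best possible, and earlier methods reach it in only one of the two directions. We show that a one-sided bound would force almost all square roots of integers to lie exponentially close to progressions of small rank, at every scale. An interpolation determinant, estimated on average over its Galois conjugates, shows that this is impossible.
\end{abstract}

\subjclass[2020]{Primary 11N56; Secondary 11P21, 11J68}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Let $r(n)$ count the representations of $n$ as a sum of two squares, and let $d(n)$ count the divisors of $n$. The circle problem of Gauss and the divisor problem of Dirichlet concern the size of
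$$
P(x):=\sum_{n\leq x}r(n)-\pi x
\quad\text{and}\quad
\Delta(x):=\sum_{n\leq x}d(n)-x(\log x+2\gamma_0-1),
$$
where $\gamma_0$ is Euler's constant. We write $\log_j$ for the $j$-fold iterated logarithm. For a positive function $h$, the notation $f=\Omega_+(h)$ means $\limsup f/h>0$, the notation $f=\Omega_-(h)$ means $\liminf f/h<0$, and $f=\Omega_\pm(h)$ means that both hold.

Ever since Hardy's work \cite{Har} of 1916, much more has been known about large values of one sign than about those of the other. Hardy found positive values of $\Delta(x)$, and negative values of $P(x)$, of size $\gg (x\log x)^{1/4}$. These results were improved by Hafner \cite{Haf} and, without control of the sign, by Soundararajan \cite{Sound} and later by Sourmelidis and by Mahatab \cite{Ma}. Lamzouri \cite{La26} has now proved that
\begin{equation}\label{Eq:Lamzouri}
\begin{aligned}
\Delta(x)&=\Omega_+\left((x\log x)^{1/4}(\log_2x)^{\frac34(2^{4/3}-1)}\right),\\
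P(x)&=\Omega_-\left((x\log x)^{1/4}(\log_2x)^{\frac34(2^{1/3}-1)}\right),
\end{aligned}
\end{equation}
and he conjectures \cite{La24} that these are the true maximal orders. Karak and Mahatab \cite{KaMa} have since obtained larger values of one specified sign in the Piltz problem over number fields.

In the opposite direction, the record goes back to Corr\'adi and K\'atai \cite{CoKa} in 1967. Building on work of Ingham \cite{In} and Gangadharan \cite{Ga}, they found negative values of $\Delta(x)$, and positive values of $P(x)$, of size
$$
x^{1/4}\exp\left(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\right).
$$
The gain over $x^{1/4}$ is smaller than any power of $\log x$, although the random model of \cite{La24} predicts $(\log x)^{1/4+o(1)}$ for both signs. The reason is Diophantine. For \eqref{Eq:Lamzouri} one needs many of the numbers $t\sqrt n$ to be close to integers, and this can be arranged for any frequencies. The opposite sign calls for an inhomogeneous approximation, and so depends on how nearly the square roots satisfy linear relations. The known lower bounds for linear forms in $K$ square roots are doubly exponentially small in $K$; see \cite{AFIT} for recent work.

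Our main result reaches the predicted power of $\log x$, up to $\eps$, \emph{in both directions} as soon as a single prime is sifted out of either problem. Let $a(1),\dots,a(m_0)$ be real numbers, not all zero, and put
$$
P_a(x):=\sum_{m\leq m_0}a(m)P(x/m)
\quad\text{and}\quad
\Delta_a(x):=\sum_{m\leq m_0}a(m)\Delta(x/m).
$$

\begin{thm}\label{Thm:Omega}
Let $\kappa<1/4$. If $\sum_m a(m)=0$, then
$$
P_a(x)=\Omega_\pm\left(x^{1/4}(\log x)^{\kappa}\right).
$$
If $\sum_m a(m)=\sum_m a(m)\log m=0$, then
$$
\Delta_a(x)=\Omega_\pm\left(x^{1/4}(\log x)^{\kappa}\right).
$$
\end{thm}

\begin{cor}\label{Cor:Examples}
Fix an integer $q\geq2$. Each of the following is $\Omega_\pm\big(x^{1/4}(\log x)^{\kappa}\big)$ for every $\kappa<1/4$.
\begin{enumerate}[\rm (i)]
\item The remainder $\#\{\mathbf n\in\Z^2:|\mathbf n-\mathbf z|^2\leq x\}-\pi x$, for the centres $\mathbf z=(\frac12,\frac12)$ and $\mathbf z=(\frac12,0)$.
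\item The remainder in the asymptotic formula for $\sum_{n\leq x,\,(n,q)=1}r(n)$.
\item The remainder in the asymptotic formula for $\sum_{n\leq x,\,(n,q)=1}d(n)$.
\end{enumerate}
\end{cor}

In each example one of the two signs follows from \eqref{Eq:Lamzouri}. For instance, the remainder for the centre $(\frac12,\frac12)$ is $P(2x)-P(x)$, and a telescoping sum shows that it inherits the $\Omega_-$ bound for $P(x)$. The new statements are $\Omega_+$ in (i) and (ii), and $\Omega_-$ in (iii). We know of no published result that gives a positive power of $\log x$ in these directions. Lamzouri's conjecture implies that Theorem \ref{Thm:Omega} is false for $\kappa>1/4$.

The theorem falls short of the full two-sided conjecture in two respects. It does not apply to $P(x)$ and $\Delta(x)$ themselves, because the vanishing conditions on $a$ are essential to the proof. It also loses a factor $(\log x)^{\eps}$, so it says nothing about the power of $\log_2x$.

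We do not prove an inhomogeneous approximation theorem. Instead we argue by contradiction, using many ranges of $x$ at once. Let $\ell$ be large, and take $\log x\asymp \ell$. We build a resonator from about $\ell^{1-\eps}$ of the lowest frequencies in Vorono\"i's formula. It is weighted by the Gamma density introduced in \cite{La26}, whose parameter we let tend to zero so that the Fourier transform is almost real. The conditions on $a$ make the Vorono\"i coefficients have mean zero. As a result, the resonated average of the smoothed error term is governed by the frequencies that \emph{fail} to resonate. We smooth with a second Gamma density, of parameter slightly larger than $1/2$. Placing it to the left or to the right of the origin gives these frequencies weights of opposite signs, so a one-sided bound for the error term becomes a two-sided bound for their contribution. Finally we remove the coefficients $a(m)$ by averaging over dilations, in the spirit of Lau and Tsang \cite{LaTs}.

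The outcome is that almost every $n$ up to an arbitrarily large power of $\ell$ must resonate, and this has strong arithmetic consequences. For a finite set $\Gamma\subset\R$ put
$$
\langle\Gamma\rangle_\ell:=\Big\{\sum_{\gamma\in\Gamma}u_\gamma\gamma:\ u_\gamma\in\Z,\ |u_\gamma|\leq\ell^3\Big\}.
$$
We call a set $\NN$ of positive integers \emph{$\eps$-compressible at scale $\ell$} if there is a set $\Gamma\subset \R$ with $|\Gamma|\leq\ell^{1-\eps}$ such that $\sqrt n$ is within $e^{-\ell}$ of $\langle\Gamma\rangle_\ell$ for every $n\in\NN$. The resonating integers form such a set. We cannot rule this out at any single scale, but the following general result rules it out at several scales simultaneously.

\begin{thm}\label{Thm:Main}
Let $k\geq2$ be an integer, and let $y$ be an integer that is large in terms of $k$. Let $\NN$ be a set of at least $y^{9k^2}$ squarefree positive integers, none of which has a prime factor larger than $y$. Then there is an integer $j$ with $3k\leq j\leq3k^2$ such that $\NN$ is not $(1/k)$-compressible at scale $y^j$.
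\end{thm}

The scales here are polynomial in $y$, whereas the square roots may generate a field of degree $2^{\pi(y)}$. Liouville's inequality loses this degree, because a linear relation makes only one conjugate small. We avoid the loss by constructing an interpolation determinant, in the sense of Laurent \cite{Lau}, whose conjugates are small on average. It is non-zero by a zero estimate of the type due to Masser \cite{Mas} and Philippon \cite{Ph}. The conclusion resembles the interval form of the quantitative Subspace Theorem \cite{EvFe}, but the bounds there are exponential in the dimension, which is too weak for our purpose.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{Thm:Main}}

In this section $\mathbb K:=\Q(\sqrt p:p\leq y)$ and $G:=\operatorname{Gal}(\mathbb K/\Q)$. For $n\in\NN$ and $\sigma\in G$ we write $\sigma(\sqrt n)=\chi_n(\sigma)\sqrt n$. Since the elements of $\NN$ are squarefree, the $\chi_n$ are distinct characters of $G$ with values $\pm1$. Implied constants may depend on $k$.

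\subsection{A zero estimate}

The first lemma is the additive case of the method of \cite{Mas,Ph}. We need to allow different summands $\Sigma_i$, so we include the proof.

\begin{lem}\label{Lem:Zero}
Let $D\geq1$, and let $\Sigma_1,\dots,\Sigma_\rho$ be finite subsets of $\C^\rho$, each containing $0$. Suppose that for every $i$ and every proper linear subspace $Z\subset\C^\rho$, the image of $\Sigma_i$ in $\C^\rho/Z$ has more than $D^{\codim Z}$ elements. Then no non-zero polynomial of degree at most $D$ vanishes on $\Sigma_1+\dots+\Sigma_\rho$.
\end{lem}

\begin{proof}
Suppose that there is such a polynomial. Let $X_0$ be its zero set, and put $X_i:=\bigcap_{s\in\Sigma_i}(X_{i-1}-s)$. Then
$$
X_0\supset X_1\supset\dots\supset X_\rho\ni0,
$$
and each $X_i$ is defined by polynomials of degree at most $D$. Since $\dim X_0=\rho-1$, we have $\dim X_i=\dim X_{i-1}$ for some $i$. Let $Y$ be an irreducible component of $X_i$ of this dimension, and put
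$$
E:=\{x:\ Y+x\subset X_{i-1}\}=\bigcap_{z\in Y}(X_{i-1}-z).
$$
Then $\Sigma_i\subset E$, and $E$ is defined by polynomials of degree at most $D$.

The stabilizer $Z:=\{x:Y+x=Y\}$ is a Zariski closed subgroup of $\C^\rho$, hence a linear subspace, and it is proper. For $x\in E$ the variety $Y+x$ is one of the finitely many components of $X_{i-1}$, so $E$ is a finite union of cosets of $Z$. Intersecting $E$ with a complement of $Z$ and applying B\'ezout's inequality, we find that there are at most $D^{\codim Z}$ such cosets. This contradicts the hypothesis on $\Sigma_i$.
\end{proof}

To verify the hypothesis we use the Galois invariance of a maximal destabilizing subspace, a device familiar from the work of Faltings and W\"ustholz \cite{FaWu}.

\begin{lem}\label{Lem:Dense}
Let $B\geq 1$ be an integer, let $\NN'\subset\NN$, and let $f:\NN'\to\Z^\rho$. Suppose that $\NN'$ is a disjoint union of $\rho B$ sets of size $\rho$, each of which is mapped by $f$ onto a basis of $\Q^\rho$. For $S\subset\NN'$ put
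\begin{equation}\label{Eq:Points}
x(S):=\sum_{n\in S}\frac{f(n)}{\sqrt n}\in\mathbb K^\rho .
\end{equation}
Then no non-zero polynomial of degree less than $2^B$ vanishes at all the points $x(S)$.
\end{lem}

\begin{proof}
Split $\NN'$ into $\rho$ batches, each a union of $B$ of the given sets. Put $v_n:=f(n)/\sqrt n$, and let $\Sigma_i$ be the set of subset sums of the $v_n$ with $n$ in the $i$-th batch. The points $x(S)$ make up $\Sigma_1+\dots+\Sigma_\rho$.

Fix a batch, and let $V$ be the $\Q$-span of its vectors $v_n$. The group $G$ acts on the line $\Q v_n$ through $\chi_n$, and these characters are distinct. Hence $\dim_\Q V=\rho B$, and every $G$-stable subspace of $V$ is spanned by the $v_n$ that it contains.

For a $\Q$-subspace $U\subset V$, let $\rk U$ be the dimension of its complex span, and put
$$
\phi(U):=\dim_\Q U-B\rk U.
$$
This function is $G$-invariant and satisfies $\phi(U+U')+\phi(U\cap U')\geq\phi(U)+\phi(U')$. Therefore the sum $U_0$ of all the subspaces that maximize $\phi$ also maximizes $\phi$, and it is $G$-stable. So $U_0$ is spanned by some of the $v_n$. Each of the $B$ bases supplies at most $\rk U_0$ of them, whence $\phi(U_0)\leq0$.

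It follows that $\dim_\Q(V\cap Z)\leq B\dim Z$ for every subspace $Z\subset\C^\rho$. Thus at least $B\codim Z$ of the $v_n$ in the batch are linearly independent over $\Q$ modulo $Z$, and their $2^{B\codim Z}$ subset sums are distinct modulo $Z$. Now apply Lemma \ref{Lem:Zero} with $D=2^B-1$.
\end{proof}

\subsection{Choosing coordinates adapted to the scales}

Put
$$
j_0:=3k,\qquad J:=3k^2,\qquad L:=y^J,\qquad B:=\lceil2\log L\rceil,
$$
so that $2^B>L$. For the rest of this section we suppose, contrary to Theorem \ref{Thm:Main}, that $\NN$ is $(1/k)$-compressible at scale $y^j$ for every $j_0\leq j\leq J$.

\begin{lem}\label{Lem:Coordinates}
There are integers $1\leq\rho_{j_0}\leq\dots\leq\rho_J=\rho$ with $\rho_j\leq2y^{j-j/k}$, a set $\NN'$ and a map $f=(f_1,\dots,f_\rho)$ satisfying the hypothesis of Lemma \ref{Lem:Dense}, and a vector $\theta\in\R^\rho$, such that the following hold.
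\begin{enumerate}[\rm (a)]
\item For $n\in\NN'$ we have $|f_i(n)|\leq L^3$ for all $i$, and $|\theta\cdot f(n)-\sqrt n|\leq e^{-L}$.
\item We have $|\theta_i|\leq\exp(y^{3k-2})$ for all $i$, and $|\theta_1|\geq L^{-4}$.
\item If $j_0<j\leq J$ and $\rho_{j-1}<i\leq\rho_j$, then $|\theta_i|\leq\exp(-y^{j-1}/3)$.
\end{enumerate}
\end{lem}

\begin{proof}
Compressibility at scale $y^j$ provides at most $y^{j-j/k}$ functions $\NN\to\Z$, bounded by $L^3$, some real linear combination of which is within $\exp(-y^j)$ of $\sqrt n$ on $\NN$. Call these the functions of level $j$. There are at most $2y^{j-j/k}$ functions of level at most $j$. Together, the functions of all levels define a map $\mathbf g:\NN\to\Z^A$ with $A\leq2Ly^{-3k}$. We have $\mathbf g(n)\neq0$ for all $n$, since $\sqrt n\geq1$.

Remove from $\NN$ a maximal subset on which the vectors $\mathbf g(n)$ are linearly independent, and repeat this with what remains. Since $|\NN|\geq L^3\geq A^3B$, we can take at least $A^2B$ steps. The spans of the successive subsets form a decreasing chain of non-zero subspaces of $\Q^A$. Hence at least $AB$ of these subsets have the same span, of dimension $\rho$ say. Let $\NN'$ be the union of $\rho B$ of them.

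Restrict all our functions to $\NN'$, and let $\rho_j$ be the dimension of the span of those of level at most $j$. Choose $f_1,\dots,f_\rho$ among them so that $f_1,\dots,f_{\rho_j}$ is a basis of this span for each $j$. Then $\NN'$ and $f$ satisfy the hypothesis of Lemma \ref{Lem:Dense}. For each $j$ there is a vector $\theta^{(j)}\in\R^\rho$, supported on the first $\rho_j$ coordinates, such that
$$
|\theta^{(j)}\cdot f(n)-\sqrt n|\leq\exp(-y^j)\qquad(n\in\NN').
$$
We take $\theta:=\theta^{(J)}$, which gives (a).

The integer matrix $(f_i(n))_{i\leq\rho_j,\,n\in\NN'}$ has a non-zero minor of order $\rho_j$. By Cramer's rule, any $\vartheta\in\R^\rho$ supported on the first $\rho_j$ coordinates therefore satisfies
$$
\max_i|\vartheta_i|\leq L^{4\rho_j}\max_{n\in\NN'}|\vartheta\cdot f(n)|.
$$
Here $L^{4\rho_j}=\exp(O(y^{j-3}\log y))$. Moreover $\sqrt n\leq2^y$ for $n\in\NN$, because $\prod_{p\leq y}p\leq4^y$. We deduce that
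$$
\max_i|\theta^{(j_0)}_i|\leq\exp(y^{3k-2}/2),
\qquad
\max_i|\theta_i^{(j)}-\theta_i^{(j-1)}|\leq\exp(-y^{j-1}/2)\quad(j>j_0).
$$
Summing these bounds gives (c) and the first part of (b). Finally, $|\theta\cdot f(n)|\geq1/2$ for $n\in\NN'$, so $|\theta_i|\geq L^{-4}$ for some $i$. By (c) we must have $i\leq\rho_{j_0}$, and after reordering the first $\rho_{j_0}$ coordinates we may assume that $i=1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main}}

We divide the variables $X_1,\dots,X_\rho$ into blocks. Block $j_0$ consists of the $X_i$ with $i\leq\rho_{j_0}$, and for $j>j_0$ block $j$ consists of the $X_i$ with $\rho_{j-1}<i\leq\rho_j$. Put $H:=\lceil3\rho\sqrt B\,\rceil$ and $s:=2H+1$, and define
$$
s_{j_0}:=s,\qquad s_j:=L/y^{j-1}\quad(j_0<j\leq J),\qquad D_j:=2J\rho_js_j\quad (j_0\leq j\leq J).
$$
Since $\rho\leq2Ly^{-3k}$ and $\rho_j\leq2y^{j-3}$, we have
\begin{equation}\label{Eq:Degrees}
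s\ll Ly^{-3k}\sqrt{\log y}
\qquad\text{and}\qquad
D:=\sum_{j=j_0}^JD_j\ll L/y^2.
\end{equation}
Let $\M$ be the set of monomials of degree at most $D_j$ in block $j$ for every $j$. Define $\M'$ in the same way with $D_j-s_j$ in place of $D_j$. Write $M=|\M|$ and $M'=|\M'|$. Block $j$ has at most $\rho_j$ variables, so
\begin{equation}\label{Eq:Half}
\frac{M'}{M}\geq\prod_{j=j_0}^J\left(1-\frac{s_j}{D_j}\right)^{\rho_j}\geq\left(1-\frac1{2J}\right)^J\geq\frac12.
\end{equation}
Also $\log M\leq\rho\log(D+1)\ll L/y$.

As $D<2^B$, Lemma \ref{Lem:Dense} shows that the monomials in $\M$ are linearly independent as functions on the points \eqref{Eq:Points}. So there are subsets $S_1,\dots,S_M$ of $\NN'$ such that
$$
\mathcal D:=\det\big(\mathfrak m(x(S_\nu))\big)_{\nu\leq M,\ \mathfrak m\in\M}
$$
is a non-zero element of $\mathbb K$. Put $\Pi:=\prod_{p\leq y}\sqrt p\leq2^y$. The coordinates of $\Pi\, x(S)$ are algebraic integers, and hence so is $\Pi^{DM}\mathcal D$. Its norm has absolute value at least $1$, so by \eqref{Eq:Degrees},
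\begin{equation}\label{Eq:Lower}
\frac1{|G|}\sum_{\sigma\in G}\log|\sigma\mathcal D|\geq-DMy\geq-O(ML/y).
\end{equation}

We now bound the same average from above. Since $|\NN'|=\rho^2B\leq L^2$, Lemma \ref{Lem:Coordinates}(a) shows that the coordinates of $\sigma x(S)$ are at most $L^5$ in absolute value, and that
\begin{equation}\label{Eq:NearInteger}
\Big|\theta\cdot\sigma x(S)-\sum_{n\in S}\chi_n(\sigma)\Big|\leq L^2e^{-L}
\end{equation}
for \emph{every} $\sigma\in G$. Call $S$ \emph{good for $\sigma$} if $|\sum_{n\in S}\chi_n(\sigma)|\leq H$. By the orthogonality of characters, the mean square of this sum over $G$ is $|S|\leq H^2/9$. Therefore, if $b_\sigma$ denotes the number of $\nu$ for which $S_\nu$ is not good for $\sigma$, then
\begin{equation}\label{Eq:Bad}
\frac1{|G|}\sum_{\sigma\in G}b_\sigma\leq\frac M9 .
\end{equation}

Consider the real polynomial
$$
Q(X):=\prod_{h=-H}^H(\theta\cdot X-h),
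$$
of degree $s$. Let $\widetilde Q$ be obtained from $Q$ by deleting every monomial whose degree in some block $j>j_0$ exceeds $s_j$. At a point $X=\sigma x(S)$, expand $Q$ into $(\rho+1)^s$ products of $s$ factors. Each factor is at most $W:=L^5\exp(y^{3k-2})$ in absolute value, and \eqref{Eq:Degrees} gives
$$
\big((\rho+1)W\big)^s=\exp(O(L/y)).
$$
In particular $|\widetilde Q(\sigma x(S))|\leq\exp(O(L/y))$. A deleted product has more than $s_j$ factors $\theta_iX_i$ from some block $j>j_0$, and by Lemma \ref{Lem:Coordinates}(c) each of these is at most $W\exp(-y^{j-1}/3)$ in absolute value. Since $s_jy^{j-1}=L$, the deleted products contribute at most $\exp(-L/3+O(L/y))$ in total. If $S$ is good for $\sigma$, then \eqref{Eq:NearInteger} gives $|Q(\sigma x(S))|\leq L^2e^{-L}s^{s}$. We conclude that
\begin{equation}\label{Eq:Small}
|\widetilde Q(\sigma x(S))|\leq\exp\big(-L/3+O(L/y)\big)\quad\text{whenever $S$ is good for $\sigma$.}
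\end{equation}

For $\mathfrak m\in\M'$, the polynomial $\widetilde Q\mathfrak m$ is a linear combination of monomials in $\M$. It contains $X_1^s\mathfrak m$ with coefficient $\theta_1^s$, and all its other monomials have smaller degree in $X_1$. In the determinant
$$
\sigma\mathcal D=\det\big(\mathfrak m(\sigma x(S_\nu))\big)_{\nu,\mathfrak m},
$$
replace the column of $X_1^s\mathfrak m$ by the column of values of $\widetilde Q\mathfrak m$, for every $\mathfrak m\in\M'$. This transformation is triangular when the monomials are ordered by their degree in $X_1$. It multiplies the determinant by $\theta_1^{sM'}$, and $|\theta_1|^{sM'}\geq\exp(-O(ML/y))$.

Every entry of the new matrix is at most $\exp(O(L/y))$ in absolute value, because $L^{5D}=\exp(O(L/y))$. In each of the $M!\leq\exp(O(ML/y))$ terms of its determinant, at least $M'-b_\sigma$ factors lie in a new column and a good row. By \eqref{Eq:Small},
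$$
\log|\sigma\mathcal D|\leq-\frac L3(M'-b_\sigma)+O(ML/y).
$$
Averaging over $\sigma$ and using \eqref{Eq:Half} and \eqref{Eq:Bad}, we obtain
$$
\frac1{|G|}\sum_{\sigma\in G}\log|\sigma\mathcal D|\leq-\frac{7}{54}ML+O(ML/y).
$$
For large $y$ this contradicts \eqref{Eq:Lower}, and Theorem \ref{Thm:Main} follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Application to the divisor and circle problems}

We write $e(z):=e^{2\pi iz}$. For $0<\alpha<1$, let $K_\alpha$ be the Gamma density used in \cite{La26}, that is, the probability density on $(0,\infty)$ proportional to $u^{\alpha-1}e^{-u}$. It satisfies
\begin{equation}\label{Eq:GammaTransform}
\int_0^\infty K_\alpha(u)e(\xi u)\,du=(1-2\pi i\xi)^{-\alpha}\qquad(\xi\in\R),
\end{equation}
and these values lie in the sector $|\arg z|<\pi\alpha/2$. We shall also use the elementary bounds
\begin{equation}\label{Eq:GammaTails}
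\int_0^vK_\alpha(u)\,du\leq2v^\alpha\quad(v>0),
\qquad
\int_v^\infty K_\alpha(u)\,du\leq e^{-v}\quad(v\geq1).
\end{equation}
For a probability measure $\mu$ we put $\widehat\mu(\lambda):=\int e(\lambda t)\,d\mu(t)$. The next lemma constructs our resonator.

\begin{lem}\label{Lem:Resonator}
Let $0<\eps<1/12$, let $\ell$ be large in terms of $\eps$, and let $\Gamma\subset\R$ satisfy $|\Gamma|\leq\ell^{1-2\eps}$. There is a probability measure $\mu$ on $(0,\infty)$ with the following properties.
\begin{enumerate}[\rm (a)]
\item The complement of $[e^\ell,e^{5\ell/2}]$ has measure at most $1/\ell$.
\item We have $|\im\widehat\mu(\lambda)|\leq2\ell^{-\eps}$ for all $\lambda\in\R$.
\item We have $\re\widehat\mu(\gamma)\geq1-1/\ell$ for all $\gamma\in\Gamma$.
\item If $|\widehat\mu(\lambda)|>1/2$, then $\lambda$ is within $e^{-\ell}$ of $\langle\Gamma\rangle_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
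Put $U:=\lfloor\ell^3\rfloor$, $T:=e^{2\ell}$ and $\eta:=\ell^{-\eps}$. Let
$$
R(t):=\prod_{\gamma\in\Gamma}\cos^{2U}(\pi\gamma t)=\sum_{v\in\langle\Gamma\rangle_\ell}c_v\,e(vt).
$$
The coefficients $c_v$ are non-negative and sum to $1$, and $c_0\geq(2U+1)^{-|\Gamma|}$. Define
$$
d\mu(t):=\frac{1}{IT}R(t)K_\eta(t/T)\,dt,
$$
where $I$ is chosen to make the total mass $1$. By \eqref{Eq:GammaTransform},
\begin{equation}\label{Eq:MuHat}
\widehat\mu(\lambda)=\frac1I\sum_{v\in\langle\Gamma\rangle_\ell}c_v\big(1-2\pi iT(\lambda+v)\big)^{-\eta}.
\end{equation}
All the terms lie in the closed sector $|\arg z|\leq\pi\eta/2$, and $|\widehat\mu|\leq1$. This gives (b). Taking $\lambda=0$ and comparing real parts, we also find that
$$
I\geq c_0\geq\exp(-\ell^{1-3\eps/2}).
$$

Since $0\leq R\leq1$, the bounds \eqref{Eq:GammaTails} show that the measure in (a) is at most $I^{-1}\big(2e^{-\eta\ell}+\exp(-e^{\ell/2})\big)\leq1/\ell$. For (c), note that $R(t)\leq e^{-\ell^2/5}$ whenever $\sin^2(\pi\gamma t)\geq1/(4\ell)$. Hence
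$$
1-\re\widehat\mu(\gamma)=2\int\sin^2(\pi\gamma t)\,d\mu(t)\leq\frac1{2\ell}+\frac{2e^{-\ell^2/5}}{I}\leq\frac1\ell .
$$
Finally, if $\lambda$ is not within $e^{-\ell}$ of the symmetric set $\langle\Gamma\rangle_\ell$, then \eqref{Eq:MuHat} gives $|\widehat\mu(\lambda)|\leq I^{-1}e^{-\eta\ell}\leq1/2$. This proves (d).
\end{proof}

We treat the two problems together. Let $(E,g,c,b,\beta)$ stand for either
$$
\Big(\Delta,\ d,\ \frac1{\pi\sqrt2},\ 2,\ -\frac\pi4\Big)
\qquad\text{or}\qquad
\Big(P,\ r,\ -\frac1\pi,\ 1,\ \frac\pi4\Big).
$$
Accordingly $E_a$ denotes $\Delta_a$ or $P_a$, and we assume that $a$ satisfies the corresponding hypothesis of Theorem \ref{Thm:Omega}. We use the truncated Vorono\"i formula in the form recorded in \cite[Section 3]{La26}: if $X$ is large and $N=\lfloor X^{31/10}\rfloor$, then uniformly for $\sqrt X\leq t\leq X^3$,
\begin{equation}\label{Eq:Voronoi}
\frac{E(t^2)}{c\sqrt t}=\re\Big(e^{i\beta}\sum_{n\leq N}\frac{g(n)}{n^{3/4}}\,e(b\sqrt n\,t)\Big)+O(1).
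\end{equation}
The following proposition turns a one-sided bound for $E_a$ into a statement about square roots.

\begin{pro}\label{Pro:Compress}
Let $0<\eps<1/12$, and suppose that
\begin{equation}\label{Eq:OneSided}
c^{-1}E_a(x)\geq-x^{1/4}(\log x)^{1/4-3\eps}\quad\text{for all large }x.
\end{equation}
Let $0<\delta<1/4$ be such that $\sum_ma(m)m^\delta\neq0$. Then for every large $\ell$ there is a set $\NN_\ell$ of positive integers which is $\eps$-compressible at scale $\ell$ and satisfies
$$
\sum_{n\notin\NN_\ell}\frac{g(n)}{n^{1+\delta}}\ll_{a,\eps,\delta}\ell^{-\eps}.
$$
\end{pro}

\begin{proof}
Implied constants may depend on $a$, $\eps$ and $\delta$. Put
$$
X:=e^\ell,\qquad\alpha:=\tfrac12+2\delta,\qquad\Lambda:=\ell^{1/2-3\eps},
$$
and note that $1\leq\ell^{1/4-3\eps}\leq\ell^{-\eps}\Lambda^\alpha$. Write
$$
c_{m,n}:=\frac{a(m)g(n)}{m^{1/4}n^{3/4}},\qquad\lambda_{m,n}:=b\sqrt{n/m},
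$$
and, with $N$ as in \eqref{Eq:Voronoi},
$$
F(t):=\re\Big(e^{i\beta}\sum_{m\leq m_0}\sum_{n\leq N}c_{m,n}\,e(\lambda_{m,n}t)\Big).
$$
By \eqref{Eq:Voronoi} and \eqref{Eq:OneSided} we have $F(t)\geq-O(\ell^{-\eps}\Lambda^\alpha)$ for $X^{3/4}\leq t\leq X^3$. Trivially $F(t)\ll X^4$ for all real $t$.

\smallskip
\emph{Step 1: Smoothing on either side.} For each choice of sign, define
$$
F_\pm(t):=\int_0^\infty F(t\pm u/\Lambda)K_\alpha(u)\,du
=\re\Big(e^{i\beta}\sum_{m\leq m_0}\sum_{n\leq N}c_{m,n}\,\varphi_\pm(n/m)\,e(\lambda_{m,n}t)\Big),
$$
where $\varphi_\pm(v):=(1\mp2\pi ib\sqrt v/\Lambda)^{-\alpha}$. The range $u>\sqrt X$ contributes $O(1)$ by \eqref{Eq:GammaTails}, so
\begin{equation}\label{Eq:SmoothedLower}
F_\pm(t)\geq-O(\ell^{-\eps}\Lambda^\alpha)\qquad(X^{4/5}\leq t\leq X^{14/5}).
\end{equation}
Since $3/4+\alpha/2=1+\delta$, we have
\begin{equation}\label{Eq:Absolute}
c_{m,n}\,\varphi_\pm(n/m)\ll\Lambda^\alpha g(n)n^{-1-\delta}.
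\end{equation}
In particular $F_\pm(t)\ll\Lambda^\alpha$ for all real $t$, and extending the sum to all $n\geq1$ changes $F_\pm(t)$ by $O(1)$.

We claim that
\begin{equation}\label{Eq:AtZero}
F_\pm(0)\ll1.
\end{equation}
This is the only place where the hypothesis on $a$ is used. Put
$$
S(v):=\sum_{m\leq m_0}\frac{a(m)}m\sum_{n\leq mv}g(n),
$$
which vanishes for $v<1/m_0$. Its main term is $\pi v\sum_ma(m)$ in the circle case, and $v\sum_ma(m)(\log v+\log m+2\gamma_0-1)$ in the divisor case. In both cases this is zero, so the elementary bound $E(x)\ll\sqrt x$ gives $S(v)\ll\sqrt v$. We also have $|\varphi_\pm(v)|\leq1$ and $|\varphi_\pm'(v)|\leq1/v$. Integration by parts now yields
$$
\sum_{m\leq m_0}\sum_{n\geq1}c_{m,n}\,\varphi_\pm(n/m)=\int_0^\infty v^{-3/4}\varphi_\pm(v)\,dS(v)\ll\int_{1/m_0}^\infty v^{-5/4}\,dv\ll1,
$$
which proves \eqref{Eq:AtZero}.

\smallskip
\emph{Step 2: Resonance.} Let $\mathcal H$ be the group of positive rationals generated by the primes $p\leq m_0$. For $h=\prod_pp^{k_p}\in\mathcal H$ put $w(h):=\sum_p|k_p|$. Let
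$$
\Gamma:=\big\{\sqrt{nh}:\ 1\leq n\leq\ell^{1-3\eps},\ h\in\mathcal H,\ w(h)\leq2(\log\ell)^2\big\}.
$$
Then $|\Gamma|\leq\ell^{1-2\eps}$ for large $\ell$. Let $\mu$ be the measure that Lemma \ref{Lem:Resonator} attaches to the set $b\Gamma$, and define
$$
\psi(\lambda):=1-\re\widehat\mu(\lambda),
\qquad
\Psi(h):=\sum_{n\geq1}\frac{g(n)}{n^{1+\delta}}\,\psi\big(b\sqrt{nh}\big)\quad(h\in\mathcal H).
$$
Both functions are non-negative and bounded. Our aim is to prove that $\Psi(1)\ll\ell^{-\eps}$.

Let $h\in\mathcal H$ satisfy $w(h)\leq(\log\ell)^2$, so that $X^{-1/10}\leq\sqrt h\leq X^{1/10}$. By \eqref{Eq:SmoothedLower}, Lemma \ref{Lem:Resonator}(a) and the bound $F_\pm\ll\Lambda^\alpha$,
$$
\int F_\pm(\sqrt h\,t)\,d\mu(t)\geq-O(\ell^{-\eps}\Lambda^\alpha).
$$
We integrate term by term and write $\widehat\mu=1-\psi+O(\ell^{-\eps})$, using Lemma \ref{Lem:Resonator}(b). The term $1$ contributes $F_\pm(0)$. Hence \eqref{Eq:Absolute} and \eqref{Eq:AtZero} give
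\begin{equation}\label{Eq:Defect}
\re\Big(e^{i\beta}\sum_{m\leq m_0}\sum_{n\geq1}c_{m,n}\,\varphi_\pm(n/m)\,\psi\big(b\sqrt{nh/m}\big)\Big)\leq O(\ell^{-\eps}\Lambda^\alpha).
\end{equation}

For $n>\ell^{1-3\eps}$ we have $\Lambda/\lambda_{m,n}\ll\ell^{-\eps}$, and therefore
$$
\varphi_\pm(n/m)=e^{\pm i\pi\alpha/2}\Big(\frac{\Lambda}{2\pi\lambda_{m,n}}\Big)^\alpha\big(1+O(\ell^{-\eps})\big).
$$
For $n\leq\ell^{1-3\eps}$ we have $\sqrt{nh/m}\in\Gamma$, so $\psi(b\sqrt{nh/m})\leq1/\ell$ by Lemma \ref{Lem:Resonator}(c). Thus we may replace $\varphi_\pm(n/m)$ by $e^{\pm i\pi\alpha/2}(\Lambda/2\pi\lambda_{m,n})^\alpha$ in every term of \eqref{Eq:Defect}, at a total cost of $O(\ell^{-\eps}\Lambda^\alpha)$. Dividing by $(\Lambda/2\pi b)^\alpha$, we get
$$
\cos\Big(\beta\pm\frac{\pi\alpha}2\Big)\sum_{m\leq m_0}a(m)m^\delta\,\Psi(h/m)\leq O(\ell^{-\eps}).
$$
Since $|\beta|=\pi/4$ and $\pi\alpha/2=\pi/4+\pi\delta$, the two cosines are $\cos\pi\delta>0$ and $-\sin\pi\delta<0$, in some order. We therefore obtain the two-sided bound
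\begin{equation}\label{Eq:TwoSided}
\sum_{m\leq m_0}a(m)m^\delta\,\Psi(h/m)\ll\ell^{-\eps}\qquad\big(w(h)\leq(\log\ell)^2\big).
\end{equation}

\smallskip
\emph{Step 3: Averaging over dilations.} Put $a_\delta:=\sum_ma(m)m^\delta\neq0$. Since $|w(hm)-w(h)|\leq w(m)$, we can fix $\tau>0$, depending only on $a$ and $\delta$, such that
$$
\frac1{a_\delta}\sum_{m\leq m_0}a(m)m^\delta e^{-\tau w(hm)}\geq\frac12e^{-\tau w(h)}\qquad\text{for all }h\in\mathcal H.
$$
Multiply by $\Psi(h)\geq0$ and sum over $h$. All the series converge absolutely, and the substitution $h\mapsto h/m$ gives
$$
\frac12\Psi(1)\leq\frac12\sum_{h\in\mathcal H}e^{-\tau w(h)}\Psi(h)\leq\frac1{a_\delta}\sum_{h\in\mathcal H}e^{-\tau w(h)}\sum_{m\leq m_0}a(m)m^\delta\,\Psi(h/m).
$$
The terms with $w(h)\leq(\log\ell)^2$ contribute $O(\ell^{-\eps})$ by \eqref{Eq:TwoSided}. The others contribute $O(e^{-\tau(\log\ell)^2/2})$, since $\Psi$ is bounded. Hence $\Psi(1)\ll\ell^{-\eps}$.

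Finally, let $\NN_\ell:=\{n\geq1:\psi(b\sqrt n)<1/2\}$. By Lemma \ref{Lem:Resonator}(d), and since $b\geq1$, the number $\sqrt n$ is within $e^{-\ell}$ of $\langle\Gamma\rangle_\ell$ for each $n\in\NN_\ell$. So $\NN_\ell$ is $\eps$-compressible at scale $\ell$, and
$$
\sum_{n\notin\NN_\ell}\frac{g(n)}{n^{1+\delta}}\leq2\Psi(1)\ll\ell^{-\eps},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Omega}]
Suppose that one of the two omega estimates for $E_a$ fails for some $\kappa<1/4$. Choose an integer $k>12$ with $\kappa\leq1/4-3/k$, and put $\eps:=1/k$. After replacing $a$ by $-a$ if necessary, we have \eqref{Eq:OneSided}. Put $u:=10k^2$. The entire function $z\mapsto\sum_ma(m)m^z$ does not vanish identically, so we may fix $0<\delta\leq1/u$ with $\sum_ma(m)m^\delta\neq0$.

Let $y$ be a large integer, and let $\mathcal S$ be the set of products of $u$ distinct primes $p\leq y$ with $p\equiv1\pmod4$. Then $|\mathcal S|\gg_u(y/\log y)^u$. Every $n\in\mathcal S$ satisfies $n\leq y^u$ and $g(n)\geq1$. For each integer $j$ with $3k\leq j\leq3k^2$, Proposition \ref{Pro:Compress} with $\ell=y^j$ gives
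$$
|\mathcal S\setminus\NN_{y^j}|\leq y^{u(1+\delta)}\sum_{n\notin\NN_{y^j}}\frac{g(n)}{n^{1+\delta}}\ll y^{u+1-j/k}\leq y^{u-2}.
$$
Consequently, for large $y$ the set
$$
\NN:=\mathcal S\cap\bigcap_{j=3k}^{3k^2}\NN_{y^j}
$$
has at least $y^{u-1}\geq y^{9k^2}$ elements. These are squarefree and have no prime factor larger than $y$. Moreover $\NN$ is $(1/k)$-compressible at every scale $y^j$ with $3k\leq j\leq3k^2$. This contradicts Theorem \ref{Thm:Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Examples}]
Since $r(2n)=r(n)$, we have
$$
\sum_{\substack{n\leq x\\ n\text{ odd}}}r(n)=\frac{\pi x}{2}+P(x)-P(x/2).
$$
The lattice points for the centre $(\frac12,\frac12)$ correspond to the pairs of odd integers $(u,v)$ with $u^2+v^2\leq4x$. These pairs are exactly the representations of the numbers $2n$ with $n\leq2x$ odd, so the remainder is $P(2x)-P(x)$. For the centre $(\frac12,0)$ we count half of the representations of the odd numbers $n\leq4x$, so the remainder is $\frac12(P(4x)-P(2x))$. Part (i) follows from Theorem \ref{Thm:Omega} with $a(1)=1$ and $a(2)=-1$.

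The remainders in (ii) and (iii) are $P_a(x)$ and $\Delta_a(x)$, where $\sum_ma(m)m^{-z}$ equals
$$
\prod_{p\mid q}(1-p^{-z})(1-\chi_4(p)p^{-z})
\qquad\text{and}\qquad
\prod_{p\mid q}(1-p^{-z})^2
$$
respectively, and $\chi_4$ is the non-trivial character modulo $4$. The first product vanishes at $z=0$, and the second vanishes there to order at least two. These are the hypotheses of Theorem \ref{Thm:Omega}.
\end{proof}

\end{document}
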